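# Normal matrices without Gomory families, and two questions of Sturmfels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoşten and Thomas proved that every Δ-normal matrix has a Gomory family of integer programs, and asked whether normality suffices. We give an explicit graded normal 25 × 30 matrix with no Gomory family. Every monomial initial ideal of its toric ideal has an embedded prime, so none is Cohen–Macaulay. This answers a question of Sturmfels. We also disprove Sturmfels' conjecture that a graded normal toric ideal of dimension $d$ has a Gröbner basis of degree at most $d$. In fact, no bound linear in $d$ holds.

## 1. Introduction

Throughout, $A$ is a $d\times n$ integer matrix with $\mathbb ZA=\mathbb Z^d$ and $\ker A\cap\mathbb R^n_{\ge0}=\{0\}$. It is *normal* if $\mathbb NA=\operatorname{cone}(A)\cap\mathbb Z^d$. It is *graded* if every vector in $\ker A$ has coordinate sum zero. The columns of a graded normal matrix are the lattice points of a normal lattice polytope of dimension $d-1$. We write $I_A$ for the toric ideal of $A$, in variables $X_1,\dots,X_n$ over any field.

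For $c\in\mathbb R^n$ and $b\in\mathbb NA$, consider the integer program
$$IP_{A,c}(b):\qquad \min\{c\cdot x: Ax=b,\ x\in\mathbb N^n\}.$$
The cost $c$ is *generic* if each of these programs has a unique optimum. A generic $c$ induces a regular triangulation $\Delta_c$ of $\operatorname{cone}(A)$.

The *group relaxation* indexed by a face $\tau\in\Delta_c$ drops the constraints $x_i\ge0$ for $i\in\tau$ and keeps integrality. It *solves* the program if its optimum is nonnegative. It is a *Gomory relaxation* if $\tau$ is a maximal face. The family $IP_{A,c}$ is a *Gomory family* if each of its programs is solved by a Gomory relaxation. Equivalently, $\operatorname{in}_c(I_A)$ has no embedded primes.

### Previous results

The matrix $A$ is *Δ-normal* if $\operatorname{cone}(A)$ has a regular triangulation in which the lattice points of each maximal cone are generated by the columns lying in that cone. The main positive results are the following.

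- Hoşten and Thomas proved that every Δ-normal matrix has a Gomory family [HT, Theorem 4.7]. Using Sebő's work [Se], they obtained the same for normal matrices with $d\le3$ [HT, Theorem 5.2].
- O'Shea and Thomas [OT] proved that the initial ideal constructed for a Δ-normal matrix is Cohen–Macaulay, and that it is generated in degree at most $d$ when $A$ is graded.
- Dueck, Hoşten and Sturmfels [DHS] proved that normal matrices with $n-d\le2$ have squarefree initial ideals, and hence Gomory families.

Bruns and Hoşten [BH] announced a further sufficient condition for a Cohen–Macaulay initial ideal. For each of the three conclusions known for Δ-normal matrices, it has been asked whether normality is enough.

1. Does every normal matrix have a Gomory family? This is [HT, Problem 5.1].
2. Does every normal toric ideal have a Cohen–Macaulay monomial initial ideal? This question is due to Sturmfels; see [OT, Question 1.1]. Normal toric ideals are Cohen–Macaulay [Ho], and the version for all Cohen–Macaulay toric ideals is recorded as a longstanding conjecture in [DHS].
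3. If $A$ is graded and normal, does $I_A$ have a Gröbner basis of degree at most $d$? Sturmfels conjectured that it does; see [St2, Conjecture 2.8] and [OT, Conjecture 1.2]. Linear changes of coordinates are not allowed.

The known counterexamples concern stronger properties. Normal matrices need not have regular unimodular triangulations [FZ, OH], and they need not be Δ-normal [HT, OT]. Even matroid toric ideals need not have quadratic Gröbner bases [BCLLM, DFMR]. To my knowledge, the three questions above have remained open.

### New results

All three questions have negative answers.

**Theorem A.** *There is a graded normal $25\times30$ matrix $A$, with entries in $\{0,\pm1\}$ and distinct columns, such that $IP_{A,c}$ is not a Gomory family for any generic $c$. Every monomial initial ideal of $I_A$ has an embedded prime. In particular, none is Cohen–Macaulay.*

**Theorem B.** *For every positive integer $K$ and every sufficiently large $d$, there is a graded normal matrix $A$ of rank $d$, with distinct columns, such that every Gröbner basis of $I_A$, for every term order, contains an element of degree greater than $Kd$.*

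The failures can occur together, and the failure of the Gomory property can grow linearly with the rank.

**Corollary C.** *The matrices in Theorem B can be chosen so that, for every generic $c$, the following also hold.*

1. *Some program in $IP_{A,c}$ is not solved by any group relaxation with $|\tau|>d-\lfloor d/26\rfloor$.*
2. *The ideal $\operatorname{in}_c(I_A)$ has an associated prime of dimension at most $d-\lfloor d/26\rfloor$.*

The proofs use no computer calculations.

## 2. Preliminaries

Write $\ker_{\mathbb Z}A=\ker A\cap\mathbb Z^n$. We use three standard facts from [St1, Chapters 1, 2, 5 and 8].

**(F1)** Generic costs and term orders produce the same monomial initial ideals of $I_A$. Each such ideal equals $\operatorname{in}_c(I_A)$ for all $c$ in a nonempty open subset of $\mathbb R^n$.

**(F2)** For generic $c$, we have $X^u\in\operatorname{in}_c(I_A)$ if and only if some $\xi\in\ker_{\mathbb Z}A$ satisfies $u+\xi\ge0$ and $c\cdot\xi<0$. For a term order $\prec$, extended to $\mathbb Z^n$, the same holds with the condition $\xi\prec0$.

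**(F3)** The minimal primes of $\operatorname{in}_c(I_A)$ are the ideals $\langle X_i:i\notin\sigma\rangle$, where $\sigma$ is a maximal face of $\Delta_c$. The columns indexed by such a $\sigma$ form a basis of $\mathbb R^d$.

The following criterion is due to Sebő; see [DHS, Proposition 3]. We include its short proof.

**Lemma 1.** *The matrix $A$ is normal if and only if for every $y\in\ker A$ there is $v\in\ker_{\mathbb Z}A$ with $v_i-y_i>-1$ for all $i$.*

*Proof.* Assume the condition, and let $b\in\operatorname{cone}(A)\cap\mathbb Z^d$. Write $b=Au=Au'$ with $u\in\mathbb Z^n$ and $u'\in\mathbb R^n_{\ge0}$. Choose $v$ for $y=u'-u$. The entries of $u+v$ are integers greater than $-1$, so $b=A(u+v)\in\mathbb NA$.

Conversely, let $A$ be normal and $y\in\ker A$. Put $u=-\lfloor y\rfloor$. Then $Au=A(u+y)$ is a lattice point of $\operatorname{cone}(A)$. Hence $u+v\ge0$ for some $v\in\ker_{\mathbb Z}A$, and $v_i\ge\lfloor y_i\rfloor>y_i-1$. ∎

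The next lemma is the familiar substitution of a product of new variables for each old variable. It converts weighted degrees into ordinary degrees.

**Lemma 2.** *Let $A$ be normal, and let $w\in\mathbb Z^n$ lie in its row space, with all $w_i\ge2$. There is a graded normal matrix $A^w$, with distinct columns and of rank $\sum_iw_i-(n-d)$, with the following property. For each monomial initial ideal $J'$ of $I_{A^w}$, there is a monomial initial ideal $J$ of $I_A$ such that every minimal generator $X^u$ of $J$ gives a minimal generator of $J'$ of degree $w\cdot u$.*

*Proof.* Put $N=\sum_i w_i$. Let $\rho:\mathbb Z^n\to\mathbb Z^N$ repeat the $i$-th coordinate $w_i$ times. The lattice $\rho(\ker_{\mathbb Z}A)$ is a direct summand of $\mathbb Z^N$. Let $A^w$ be a matrix of the quotient map by this lattice. It has the stated rank.

The coordinate sum of $\rho(\xi)$ is $w\cdot\xi$, so $A^w$ is graded. The condition in Lemma 1 is unaffected by repeating coordinates, so $A^w$ is normal. No vector $\rho(\xi)$ is a difference of two distinct unit vectors, so the columns are distinct.

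Choose a term order giving $J'$, pull it back along $\rho$, and let $J$ be the resulting initial ideal of $I_A$. For $U\in\mathbb N^N$, let $m(U)_i$ be the least entry in the $i$-th block of $U$. Then
$$U+\rho(\xi)\ge0\iff m(U)+\xi\ge0.$$
By (F2), $X^U\in J'$ if and only if $X^{m(U)}\in J$. If $U\le\rho(u)$ and $U\ne\rho(u)$, then $m(U)\le u$ and $m(U)\ne u$. Thus a minimal generator $X^u$ of $J$ gives the minimal generator $X^{\rho(u)}$ of $J'$. ∎

## 3. Proof of Theorem A

The construction was suggested by the five-cycle example of Ohsugi and Hibi [OH], which rules out squarefree initial ideals. We use the two-colouring of the complete graph on five vertices that has no monochromatic triangle.

### 3.1. The matrix

For distinct $i,j\in\{0,1,2,3,4\}$, put
$$\varepsilon_{ij}=\begin{cases}+1&\text{if } i-j\equiv\pm1\pmod5,\\-1&\text{if } i-j\equiv\pm2\pmod5.\end{cases}$$
The pairs of each sign form a five-cycle. Hence every triple of indices contains pairs of both signs.

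We use 20 variables $x_{ij}$, indexed by ordered pairs of distinct indices, and 10 variables $s_{ij}$, indexed by unordered pairs. With the convention $x_{00}=0$, the rows of $A$ are the following $16+9=25$ linear forms:
$$
\begin{aligned}
&x_{ij}-x_{i0}+x_{j0} &&(i\ne j,\ j\ne0),\\
&\varepsilon_{ij}s_{ij}-s_{01}+x_{10}-x_{i0}-x_{j0} &&(\{i,j\}\ne\{0,1\}).
\end{aligned}
$$
All entries lie in $\{0,\pm1\}$. The columns other than those of $s_{01},x_{10},x_{20},x_{30},x_{40}$ form a signed permutation matrix. So $\mathbb ZA=\mathbb Z^{25}$, and these five variables are free integer coordinates on $\ker_{\mathbb Z}A$.

Define $B:\mathbb R^5\to\mathbb R^{30}$ by
$$x_{ij}=z_i-z_j,\qquad s_{ij}=\varepsilon_{ij}(z_i+z_j).\tag{1}$$
Substitution gives $AB=0$. Since $B$ is injective, $\ker A=B(\mathbb R^5)$. The vector $Bz$ is integral exactly when $z$ belongs to
$$L=\mathbb Z^5\cup\bigl(\mathbb Z+\tfrac12\bigr)^5.$$
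Thus $\ker_{\mathbb Z}A=B(L)$.

The 30 forms in (1) sum to zero, because each index lies in two positive and two negative pairs. So $A$ is graded. A nonzero vector $Bz$ has at least eight nonzero coordinates, so the columns of $A$ are distinct.

### 3.2. Normality

Let $z\in\mathbb R^5$. By Lemma 1, we need $w\in L$ such that every coordinate of $B(w-z)$ exceeds $-1$.

One of the disjoint sets $\{i:z_i\in\mathbb Z\}$ and $\{i:z_i\in\mathbb Z+\frac12\}$ has at most two elements. After translating $z$ by $(\frac12,\dots,\frac12)\in L$ if necessary, we may assume that
$$S=\{i:z_i\in\mathbb Z+\tfrac12\}$$
has at most two elements. Round each $z_i$ to a nearest integer $w_i$. If $S=\{i,j\}$ has two elements, break the ties so that
$$w_i-z_i=w_j-z_j=\varepsilon_{ij}/2.$$

A form in (1) that involves an index outside $S$ has absolute value less than $1$ at $w-z$. If $S=\{i,j\}$, the remaining forms $x_{ij},x_{ji},s_{ij}$ take the values $0,0,1$. Hence $A$ is normal.

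### 3.3. No cost gives a Gomory family

We first record an observation.

**(∗)** *Let $T$ be a triple of indices. If the nine forms in (1) with both indices in $T$ are nonnegative at $z$, then $z_t=0$ for all $t\in T$.*

Indeed, the six differences force these three coordinates to be equal. Since $T$ contains pairs of both signs, their common value is both nonnegative and nonpositive.

Let $c$ be generic, and put $\gamma_i=c\cdot Be_i$.

*Each $\gamma_i$ is nonzero.* Let $v\in\mathbb N^{30}$ be the negative part of $Be_i$, and suppose $z\in L$ satisfies $v+Bz\ge0$. By (∗), $z_j=0$ for all $j\ne i$, and so $z\in\mathbb Z^5$. The coordinates $x_{ij}$ and $x_{ji}$ then give $0\le z_i\le1$. Hence the only feasible points of $IP_{A,c}(Av)$ are $v$ and $v+Be_i$. Genericity gives $\gamma_i\ne0$.

Three of the five numbers $\gamma_i$ therefore have the same sign $\varepsilon$. Among these three indices, choose a pair $i,j$ with $\varepsilon_{ij}=\varepsilon$. Then
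$$\varepsilon\gamma_i>0,\qquad\varepsilon\gamma_j>0.\tag{2}$$
Let $T$ be the complement of $\{i,j\}$. Define $u\in\{0,1\}^{30}$ to be $0$ at $x_{ij}$, at $x_{ji}$, and at the nine variables with both indices in $T$. Let it be $1$ at the other 19 variables.

*The point $u$ is optimal for $IP_{A,c}(Au)$.* Suppose $z\in L$ and $u+Bz\ge0$. By (∗), $z$ vanishes on $T$, so $z\in\mathbb Z^5$. The coordinates $x_{ij},x_{ji}$ give $z_i=z_j$. The coordinate $s_{ij}$ gives $1+2\varepsilon z_i\ge0$, and hence $\varepsilon z_i\ge0$. By (2),
$$c\cdot Bz=(\varepsilon z_i)(\varepsilon\gamma_i+\varepsilon\gamma_j)\ge0.$$

*No Gomory relaxation solves this program.* Consider
$$u-\varepsilon Be_i\qquad\text{and}\qquad u-\varepsilon Be_j.\tag{3}$$
Both are integer solutions of $Ax=Au$, and by (2) both are strictly cheaper than $u$. The vectors $Be_i$ and $Be_j$ have entries in $\{0,\pm1\}$, and they vanish at the nine variables belonging to $T$. So each point in (3) has exactly one negative coordinate, equal to $-1$. For one point this coordinate is $x_{ij}$, and for the other it is $x_{ji}$.

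Consequently, a relaxation that drops either $x_{ij}\ge0$ or $x_{ji}\ge0$ does not solve the program. But the form $x_{ij}+x_{ji}$ vanishes on $\ker A$, so it lies in the row space of $A$. The other 28 columns therefore lie in a hyperplane, and every column basis contains one of these two columns. Every Gomory relaxation thus drops one of the two constraints. This proves that $IP_{A,c}$ is not a Gomory family.

Finally, let $J=\operatorname{in}_c(I_A)$, and let $X_{ij},X_{ji}$ be the ring variables corresponding to $x_{ij},x_{ji}$. By (F2) and (3),
$$X^u\notin J,\qquad X_{ij}X^u\in J,\qquad X_{ji}X^u\in J.$$
The proper ideal $J:X^u$ lies in an associated prime of $J$, which then contains both $X_{ij}$ and $X_{ji}$. By (F3), no minimal prime contains both. So $J$ has an embedded prime and is not Cohen–Macaulay. By (F1), this covers all monomial initial ideals. ∎

## 4. Proof of Theorem B

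It suffices to force a large degree in a bounded number of variables.

**Proposition 3.** *For every integer $k\ge2$, there are a normal matrix $A$, not necessarily graded, and a set $H$ of four of its columns such that:*

1. *the indicator vector $\mathbf 1_H$ lies in the row space of $A$;*
2. *every monomial initial ideal of $I_A$ has a minimal generator of total degree at least $k$ in the four variables indexed by $H$.*

**Proposition 3 implies Theorem B.** Take $k=5K+1$. Since $\ker A\cap\mathbb R^n_{\ge0}=\{0\}$, the row space of $A$ contains an integer vector $w^0$ with all entries at least $2$. For $M\in\mathbb N$, apply Lemma 2 with
$$w=w^0+M\mathbf 1_H.$$
The graded normal matrix $A^w$ has rank $d_0+4M$, where $d_0$ does not depend on $M$. Each of its monomial initial ideals has a minimal generator of degree at least $kM$.

Given a large $d$, take $M=\lfloor(d-d_0)/4\rfloor$. Add at most three diagonal blocks $(1)$ to reach rank $d$. This only adds variables that occur in no relation. For large $d$ we have $M\ge d/5$, so $kM>Kd$. Every minimal generator of an initial ideal is the leading monomial of an element of any corresponding Gröbner basis. Theorem B follows. ∎

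We now prove Proposition 3. We construct a lattice with many distinguished planes, and a normal matrix for which each plane is the lattice of relations of a face. We then show that every cost produces a large minimal generator on one of these faces.

### 4.1. The lattice and its admissible forms

Let
$$Q=\mathbb Z^{2k}/\mathbb Z(1,\dots,1),\qquad L=Q^{2k+1},$$
with the copies of $Q$ numbered $0,\dots,2k$. Denote the images of the unit vectors by $g_1,\dots,g_{2k}$ in copy $0$, and by $h_{i1},\dots,h_{i,2k}$ in copy $i\ge1$. Thus
$$\sum_i g_i=0,\qquad \sum_jh_{ij}=0\quad\text{for each }i.\tag{4}$$
Call two distinct generators in the same copy *siblings*. Put $L_{ij}=\mathbb Zg_i\oplus\mathbb Zh_{ij}$.

An element of $L^*=\operatorname{Hom}(L,\mathbb Z)$ is an assignment of integers to these generators, with sum zero in each copy. Write $a^-=\max(-a,0)$. Call $\beta\in L^*$ *admissible* if
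$$\beta(g_i)^-+\beta(h_{ij})^-\le1\qquad\text{for all }i,j.$$
Every admissible form satisfies
$$\beta(\lambda g_i+\mu h_{ij})>-1\qquad\text{for all } i,j \text{ and } 0\le\lambda,\mu<1.\tag{5}$$
Its values on the generators lie between $-1$ and $2k-1$. So the set $\mathcal B$ of nonzero admissible forms is finite. Define
$$B:L\to\mathbb Z^{\mathcal B},\qquad Bz=(\beta(z))_{\beta\in\mathcal B}.$$
We use the same symbol for a lattice map and its real extension.

Call a form *elementary* if it is $1$ on one generator, $-1$ on a sibling, and $0$ on all other generators. Elementary forms are admissible, are closed under negation, and generate $L^*$. Hence $B$ embeds $L$ as a direct summand of $\mathbb Z^{\mathcal B}$, and
$$B(L_{\mathbb R})\cap\mathbb R_{\ge0}^{\mathcal B}=\{0\}.\tag{6}$$
Let $D_{ij}\subset\mathcal B$ be the set of elementary forms that vanish on both $g_i$ and $h_{ij}$.

**Lemma 4.** *Fix $i,j$, and let $z\in L_{\mathbb R}$.*

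*(a) If $\beta(z)=0$ for all $\beta\in D_{ij}$, then $z\in\mathbb Rg_i+\mathbb Rh_{ij}$.*

*(b) If $\beta(z)\in\mathbb Z$ for all $\beta\in D_{ij}$, then $z=w+\lambda g_i+\mu h_{ij}$ for some $w\in L$ and $0\le\lambda,\mu<1$.*

*(c) For all integers $0\le p,q\le2k-1$, not both zero, some $\beta\in\mathcal B$ satisfies $\beta(g_i)=p$ and $\beta(h_{ij})=q$.*

*Proof.* Write $z$ as a real combination of the generators. In each copy of $Q$, consider the coefficients of the generators other than $g_i$ and $h_{ij}$. In (a) they are all equal, and in (b) they are all congruent modulo $\mathbb Z$. By subtracting real multiples of the relations (4), we can make them zero in (a) and integral in (b). This proves (a). Splitting the two remaining coefficients into integer and fractional parts proves (b).

For (c), assign $p$ to $g_i$ and $-1$ to $p$ of its siblings. Assign $q$ to $h_{ij}$ and $-1$ to $q$ of its siblings. Assign $0$ to all other generators. A negative value on $g_{i'}$ requires $i'\ne i$, while a negative value on $h_{i'j'}$ requires $i'=i$. So this form is admissible. ∎

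### 4.2. A cone with a rounding property

Define $\eta:L\to\mathbb Z^2$ by
$$\eta(g_i)=((-1)^i,0),\qquad\eta(h_{ij})=(0,(-1)^j).$$
This respects (4) because $2k$ is even. The map $\eta$ is surjective, and
$$\eta(xg_i+yh_{ij})=((-1)^ix,(-1)^jy).\tag{7}$$

The subgroup $B(\ker\eta)$ is a direct summand of $\mathbb Z^{\mathcal B}$. Let
$$\pi:\mathbb Z^{\mathcal B}\to\Lambda:=\mathbb Z^{\mathcal B}/B(\ker\eta)$$
be the quotient map, so that $\Lambda$ is a lattice. There is an injective homomorphism $\iota:\mathbb Z^2\to\Lambda$ defined by $\iota(\eta z)=\pi(Bz)$. For $u\in\mathbb R^{\mathcal B}$ and $s\in\mathbb R^2$, we have
$$\pi(u)=\iota(s)\iff u=Bz\text{ for some }z\in L_{\mathbb R}\text{ with }\eta z=s.\tag{8}$$

Since $D_{ij}$ is closed under negation, the form $u\mapsto\sum_{\beta\in D_{ij}}u_\beta$ vanishes on $B(L_{\mathbb R})$. It therefore descends to an integer linear form $\ell_{ij}$ on $\Lambda$ that vanishes on $\iota(\mathbb R^2)$. Put
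$$\varphi=\min_{i,j}\ell_{ij}.$$
The function $\varphi$ is integer-valued on $\Lambda$, nonnegative on $\pi(\mathbb R^{\mathcal B}_{\ge0})$, and invariant under translation by $\iota(\mathbb R^2)$. Define
$$C=\bigl\{\pi(u)+\iota(t):\ u\in\mathbb R^{\mathcal B}_{\ge0},\ t\in\mathbb R^2,\ \|t\|_\infty\le\varphi(\pi(u))\bigr\}.$$
This thickens the cone $\pi(\mathbb R^{\mathcal B}_{\ge0})$ in two directions, while leaving its faces $\ell_{ij}=0$ unchanged.

The condition on $t$ is the system of linear inequalities $\pm t_a\le\ell_{ij}(\pi(u))$. Thus $C$ is a linear image of a rational polyhedral cone, and is itself a rational polyhedral cone.

By (6) and linear programming duality, some strictly positive vector in $\mathbb R^{\mathcal B}$ is orthogonal to $B(L_{\mathbb R})$. It induces a linear form $\omega$ on $\Lambda_{\mathbb R}$ that vanishes on $\iota(\mathbb R^2)$. This form is positive on $C\setminus\{0\}$, because $u=0$ forces $t=0$.

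**Lemma 5.** *Let $y\in\Lambda$ and $s\in\mathbb R^2$ satisfy $y-\iota(s)\in C$. Then there is $s'\in\mathbb Z^2$ with*
$$\|s'-s\|_\infty<1\qquad\text{and}\qquad y-\iota(s')\in C.$$
*If $\varphi(y)=0$, we can arrange that $y-\iota(s')\in\pi(\mathbb N^{\mathcal B})$.*

*Proof.* Write $y-\iota(s)=\pi(u)+\iota(t)$ as in the definition of $C$. Then $\varphi(\pi(u))=\varphi(y)$ is a nonnegative integer.

Suppose first that $\varphi(y)\ge1$. For $a=1,2$, put $s'_a=\lceil s_a\rceil$ if $t_a\ge0$, and $s'_a=\lfloor s_a\rfloor$ otherwise. Then
$$|t_a+s_a-s'_a|\le\max(|t_a|,1)\le\varphi(y).$$
Hence $y-\iota(s')=\pi(u)+\iota(t+s-s')$ lies in $C$.

Now suppose that $\varphi(y)=0$. Then $t=0$, and for some $i,j$ we have $u_\beta=0$ for all $\beta\in D_{ij}$. Choose $U\in\mathbb Z^{\mathcal B}$ with $\pi(U)=y$. By (8),
$$U-u=Bz\qquad\text{for some }z\in L_{\mathbb R}\text{ with }\eta z=s.$$
For $\beta\in D_{ij}$ we have $\beta(z)=U_\beta\in\mathbb Z$. Lemma 4(b) gives $z=w+\lambda g_i+\mu h_{ij}$ with $w\in L$ and $0\le\lambda,\mu<1$. The vector
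$$U-Bw=u+B(\lambda g_i+\mu h_{ij})$$
is integral, and by (5) all its entries exceed $-1$. So it lies in $\mathbb N^{\mathcal B}$.

Put $s'=\eta w$. Then $y-\iota(s')=\pi(U-Bw)\in\pi(\mathbb N^{\mathcal B})\subseteq C$, and (7) gives $\|s'-s\|_\infty<1$. ∎

### 4.3. The normal matrix

By Gordan's lemma, the monoid $C\cap\Lambda$ is finitely generated. Lemma 5 with $s=0$ shows that its elements with $\varphi=0$ lie in $\pi(\mathbb N^{\mathcal B})$. We may therefore generate $C\cap\Lambda$ by the vectors $\pi(e_\beta)$, for $\beta\in\mathcal B$, together with a finite set $E$ on which $\varphi\ge1$.

Let $A$ have the following columns in $\Lambda\times\mathbb Z^2$, listed in four groups:
$$
(\pi(e_\beta),0)\ \ (\beta\in\mathcal B);\qquad
(y,0)\ \ (y\in E);\qquad
(\iota(e_a),e_a)\ \ (a=1,2);\qquad
(0,e_a)\ \ (a=1,2).
$$
Let $H$ consist of the last four columns. They form two pairs, as in a Lawrence lifting.

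The columns generate the lattice $\Lambda\times\mathbb Z^2$. The form $(y,r)\mapsto\omega(y)+r_1+r_2$ is positive on every column, so our standing assumptions hold. The form $(y,r)\mapsto r_1+r_2$ shows that $\mathbf 1_H$ lies in the row space. This proves part 1 of Proposition 3.

**Lemma 6.** *The matrix $A$ is normal.*

*Proof.* Let $(y,r)$ be a lattice point of $\operatorname{cone}(A)$. Then $y-\iota(s)\in C$ for some real vector $s$ with $0\le s\le r$. Choose $s'$ by Lemma 5. Since $r$ and $s'$ are integral and $\|s'-s\|_\infty<1$, we have $0\le s'\le r$. Therefore
$$(y,r)=(y-\iota(s'),0)+\sum_{a=1}^2s'_a(\iota(e_a),e_a)+\sum_{a=1}^2(r_a-s'_a)(0,e_a)$$
belongs to $\mathbb NA$. ∎

Write vectors indexed by the columns in the same four groups. For $z\in L$, put
$$\widehat z=(Bz,\ 0,\ -\eta z,\ \eta z)\in\ker_{\mathbb Z}A.$$
Let $F_{ij}=(\mathcal B\setminus D_{ij})\cup H$, regarded as a set of column indices. If $z\in L_{ij}$, then $\widehat z$ is supported on $F_{ij}$.

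**Lemma 7.** *Let $v\in\mathbb N^n$ be supported on $F_{ij}$. If $\xi\in\ker_{\mathbb Z}A$ and $v+\xi\ge0$, then $\xi=\widehat z$ for some $z\in L_{ij}$.*

*Proof.* The form $(y,r)\mapsto\ell_{ij}(y)$ is zero on the columns in $F_{ij}$ and positive on all other columns. It vanishes at $A(v+\xi)=Av$. Hence $v+\xi$, and therefore $\xi$, is supported on $F_{ij}$.

The last two coordinates of $A\xi=0$ show that $\xi=(u,0,-s,s)$ for some $s\in\mathbb Z^2$. The remaining coordinates give $\pi(u)=\iota(s)$. By (8), $u=Bz$ for some $z\in L_{\mathbb R}$ with $\eta z=s$. Since $u$ vanishes on $D_{ij}$, Lemma 4(a) gives $z\in\mathbb Rg_i+\mathbb Rh_{ij}$. Since $s$ is integral, (7) gives $z\in L_{ij}$. ∎

### 4.4. Every initial ideal has a large generator

The following lemma is the usual mediant argument for Farey sequences.

**Lemma 8.** *Let $\gamma,\delta>0$ have irrational ratio. There is a nonzero $(p,q)\in\mathbb N^2$ with $p+q\le2k-1$ such that the set*
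$$W=\{(x,y)\in\mathbb Z^2:\ px+qy\ge0,\ \ \gamma x+\delta y<0\}$$
*is nonempty, and $|x|+|y|\ge k$ for every $(x,y)\in W$.*

*Proof.* Order by slope the primitive vectors in $\mathbb N^2$ with coordinate sum at most $2k-1$. They include $(1,0)$ and $(0,1)$. The direction $(\gamma,\delta)$ lies strictly between two consecutive ones, say $f$ and $f'$.

Every lattice vector strictly between the rays of $f$ and $f'$ has coordinate sum at least $2k$. This applies to $f+f'$, so one of $f,f'$ has coordinate sum at least $k$. Call it $(p,q)$. Every nonzero lattice vector in
$$\Gamma=\operatorname{cone}\bigl((p,q),(\gamma,\delta)\bigr)$$
is either a positive integer multiple of $(p,q)$ or lies strictly between $f$ and $f'$. In both cases its coordinate sum is at least $k$.

One of $\pm(q,-p)$ lies in $W$, so $W$ is nonempty. Now let $(x,y)\in W$. The inner product with $(x,y)$ is nonnegative at $(p,q)$ and negative at $(\gamma,\delta)$, so it vanishes on a ray of $\Gamma$. That ray contains one of $\pm(y,-x)$. Hence $|x|+|y|\ge k$. ∎

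*Proof of Proposition 3, part 2.* Let $J$ be a monomial initial ideal of $I_A$. By (F1), we can write $J=\operatorname{in}_c(I_A)$ with the coordinates of $c$ linearly independent over $\mathbb Q$. Then $c\cdot\widehat z\ne0$ for every nonzero $z\in L$.

By (4), we can choose first $i$ and then $j$ such that
$$\gamma:=c\cdot\widehat g_i>0,\qquad\delta:=c\cdot\widehat h_{ij}>0.$$
The ratio $\gamma/\delta$ is irrational. Choose $(p,q)$ and $W$ by Lemma 8. By Lemma 4(c), there is $\beta\in\mathcal B$ with $\beta(g_i)=p$ and $\beta(h_{ij})=q$.

Take $(x_0,y_0)\in W$ and put $z_0=x_0g_i+y_0h_{ij}$. Let $v_0\in\mathbb N^n$ be the negative part of $\widehat z_0$. Since $c\cdot\widehat z_0<0$, (F2) gives $X^{v_0}\in J$. The vector $v_0$ is supported on $F_{ij}$. Its $\beta$-coordinate is zero, because $\beta(z_0)=px_0+qy_0\ge0$.

Let $X^v$ be a minimal generator of $J$ dividing $X^{v_0}$. Then $v$ is also supported on $F_{ij}$, and $v_\beta=0$. By (F2) and Lemma 7, there is $z=xg_i+yh_{ij}\in L_{ij}$ with
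$$v+\widehat z\ge0,\qquad \gamma x+\delta y<0.$$
The $\beta$-coordinate of the first inequality says that $px+qy\ge0$. Thus $(x,y)\in W$.

By (7), the four $H$-coordinates of $\widehat z$ are $x,-x,y,-y$ in some order. So $v+\widehat z\ge0$ implies
$$\sum_{a\in H}v_a\ \ge\ |x|+|y|\ \ge\ k.$$
This proves Proposition 3, and with it Theorem B. ∎

## 5. Proof of Corollary C

Let $t=\lfloor d/26\rfloor$ and $d'=d-25t$, so that $d'\ge d/26$. For large $d$, Theorem B with the constant $26K$ gives a matrix $A'$ of rank $d'$. Let $A$ be block diagonal, with one block $A'$ and $t$ copies of the matrix in Theorem A. Then $A$ is graded and normal, has distinct columns, and has rank $d$.

A feasible point is optimal exactly when it is optimal in each block. So every monomial initial ideal $J$ of $I_A$ is a sum of monomial initial ideals $J_\nu$ of the blocks, in disjoint sets of variables. The block $A'$ supplies a minimal generator of degree greater than $26Kd'\ge Kd$.

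For part 1, use the right-hand side from Section 3.3 in each of the $t$ small blocks, and use zero in the block $A'$. A linearly independent set of more than $d-t$ columns contains a basis of at least one small block. By Section 3.3, the corresponding relaxation does not solve the program.

For part 2, choose an associated prime $P_\nu=J_\nu:m_\nu$ in each block, with $m_\nu$ a monomial. By Theorem A, we can choose it of dimension at most $24$ in each small block. Then
$$J:\prod_\nu m_\nu=\sum_\nu P_\nu$$
is an associated prime of $J$ of dimension at most $d'+24t=d-t$. ∎

**Remaining questions.** By Theorem A and the results of [HT, DHS], the least rank of a normal matrix without a Gomory family lies between $4$ and $25$, and the least value of $n-d$ lies between $3$ and $5$. We do not determine these minima. Theorem B also leaves open whether some superlinear function of $d$ bounds the least degree of a Gröbner basis.
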